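\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newenvironment{proclaim}[1]{\par\bigskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NF}{\mathfrak N}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Boundaries of free Burnside groups and\\ the geodesic normal form}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the Poisson--Furstenberg boundary of the free Burnside group of
large odd exponent, for every nondegenerate random walk with a finite first
moment. Along almost every path, the lexicographically least geodesic word of
the current element converges to an infinite word, and these limit words form
the whole boundary. The proof produces, at a positive proportion of times, a
vertex through which every geodesic from the past of the walk to its future
must pass.
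\end{abstract}

\section*{Introduction}

\subsection{Boundaries of random walks and normal forms}

The Poisson--Furstenberg boundary (PF-boundary) of a random walk
$w_t=g_1\cdots g_t$ on a group is the measure space that records all the
information about $w_t$ persisting as $t\to\infty$; see \cite{Fu,KV}. It is easy
to define and often hard to exhibit. Vershik \cite{Ver} proposed to exhibit it
through generators and relations. One writes $w_t$ in a normal form, proves that
these words converge to an infinite word (the form is then called
\emph{stable}), and proves that the limit word is all that persists (the
boundary is then \emph{maximal}). Vershik and Malyutin \cite{VM} proved
stability for the Markov--Ivanovsky form in braid groups. Their proof uses the
boundary of a normal free subgroup, and they obtain maximality by comparison
with the geometric results of \cite{KM}.

Most known descriptions of boundaries come from one of two sources. The first is
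an action on a space of negative or nonpositive curvature. This covers
hyperbolic groups and discrete subgroups of semisimple Lie groups \cite{Kai},
groups acting on CAT(0) spaces \cite{KaMa}, free-by-cyclic groups \cite{GM}, and
acylindrically hyperbolic groups \cite{MT,CFFT}. The second is a configuration
that changes locally at each step, as in wreath products and free metabelian
groups \cite{KV,LP}.

The free Burnside group
$$B(m,n)=\langle a_1,\dots,a_m\mid x^n=1\ \text{for all }x\rangle,\qquad m\ge2,$$
falls outside both families. For large odd $n$ it is non-amenable \cite{Ad}, so
its boundary is nontrivial for every nondegenerate measure. But it is a torsion
group, so it has no free subgroups and no loxodromic elements in any action on a
hyperbolic space. Since it satisfies a law, its asymptotic cones have no cut
points \cite{DS}. We know of no earlier description of its boundary, even for
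the simple random walk. In this paper we carry out Vershik's program for this
group, including a direct proof of maximality.

\subsection{Statement of results and an illustration of the stability}

Throughout, $B=B(m,n)$, where $m\ge2$ and $n$ is odd and larger than an absolute
constant $n_0$. We write $X$ for the Cayley graph of $B$ with respect to
$a_1,\dots,a_m$, $d$ for its metric, and $|g|=d(e,g)$. The measure $\mu$ is any
probability measure on $B$ that is \emph{nondegenerate} (its support generates
$B$ as a semigroup) and has a \emph{finite first moment}
($\sum|g|\mu(g)<\infty$). It need not be symmetric, and $n_0$ does not depend on
it. We index the walk by all $t\in\Z$, with $w_0=e$.

\paragraph{Vertices common to all geodesics.}
Although $X$ has no cut points at large scale, a random path behaves as though
$X$ had many.

\begin{proclaim}{Theorem 1}
There are $k\ge1$ and $o\in B$ with the following property. Almost surely, there
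is a set of times $u\ge0$ of positive density such that, for all $s\le u$ and
$t\ge u+k$, every geodesic from $w_s$ to $w_t$ passes through $w_uo$.
\end{proclaim}

\paragraph{The description of the boundary.}
Let $\partial B$ be the horofunction boundary of $X$. It is the compact space of
pointwise limits of the functions $d(\cdot,w)-|w|$ as $|w|\to\infty$.

\begin{proclaim}{Theorem 2}
For almost every path, the functions $d(\cdot,w_t)-|w_t|$ converge as
$t\to+\infty$ to some $b\in\partial B$. If $\nu$ is the law of $b$, then
$(\partial B,\nu)$ is the PF-boundary of $(B,\mu)$.
\end{proclaim}

\paragraph{The stability of the geodesic normal form.}
Order the letters $a_i^{\pm1}$ in any way. The \emph{geodesic normal form}
$\NF(g)$ is the lexicographically least among the shortest words representing
$g$.

\begin{proclaim}{Theorem 3}
For almost every path, the words $\NF(w_t)$ converge letter by letter to an
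infinite word $\xi$. The space of infinite words, with the law of $\xi$, is the
PF-boundary of $(B,\mu)$. Moreover, $d(w_t,\xi(\lfloor\ell t\rfloor))=o(t)$,
where $\ell>0$ is the speed of the walk and $\xi(i)$ is the element represented
by the first $i$ letters of $\xi$.
\end{proclaim}

To see what has to be overcome, put $h=(n-1)/2$. Then $\NF(a_1^h)=a_1^h$, while
$\NF(a_1^{h+1})=a_1^{-h}$. A single step has rewritten the whole word. The
identity $A^{h+1}=A^{-h}$ holds for words $A$ of every length, so the same
danger is present at every scale. It cannot simply be avoided, since a random
word contains $n$-th powers of any given word with positive frequency.
Theorem~1 confines all the rewriting to finite blocks. If $o_1,o_2,\dots$ are
the vertices it provides, then for all large $t$
$$\NF(w_t)=\NF(o_1)\,\NF(o_1^{-1}o_2)\cdots\NF(o_{j-1}^{-1}o_j)\,\NF(o_j^{-1}w_t),$$
and only the last factor still changes.

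The geometric input is Olshanskii's theory of graded diagrams \cite{Ol}.
Lemma~3.1 below, on thin bands, is of a kind familiar in that theory; compare
\cite[\S17]{Ol} and \cite{Lys}. The use of cube-free words in Burnside groups
goes back to Novikov and Adian \cite{AdB}. The idea of inserting a fixed segment
that aligns the past with the future comes from renewal and pivoting arguments
in hyperbolic spaces \cite{HMM,Gou}. The main new ingredient is the counting
theorem of Section~4: only subexponentially many vertices lie on almost geodesic
paths with approximately given ends. This is what allows one exponent $n$ to
serve for all measures, however small their entropy.

\subsection{Corollaries about stable functionals}

By Theorem~2, each integer $d(g,w_t)-d(g',w_t)$ is eventually constant along
almost every path. Every other stable functional is a function of these, or
equivalently of the letters of $\xi$. The group acts on limit words by changing
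finitely many letters.

\begin{proclaim}{Corollary}
For almost every $\xi$ and every $g\in B$, there is a factorization $\xi=W\xi'$
with $W$ finite such that $g\cdot\xi=\NF(gW)\,\xi'$. The bounded $\mu$-harmonic
functions on $B$ are exactly the functions $g\mapsto\mathbf E\,F(g\cdot\xi)$
with $F$ bounded and measurable.
\end{proclaim}

For a nondegenerate measure, bounded harmonic functions are constant on the
cosets of the centre (see, for example, \cite{Gn}). Hence Theorem~3 also
describes the boundaries of Adian's torsion-free central extensions $A(m,n)$ of
$B(m,n)$ \cite{AdB}.

\subsection{Other measures and exponents}

In \cite{VM} a form is called stable when it is stable for \emph{every}
nondegenerate measure. We prove stability only under a first moment assumption,
and we do not know whether it can be removed. We do not treat even exponents,
and we do not estimate $n_0$.

\section{The Burnside group and diagrams. Definitions}

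\paragraph{1.1. Straight paths.}
Fix the constants
$$c=10^{-4},\qquad \delta=10^{-12},\qquad \eps_0=\delta/20,\qquad \theta=10^{-20}.$$
We always take $n$ large in comparison with $1/\theta$. For an edge path $V$ we
write $|V|$ for its length, $V(i)$ for its $i$-th vertex, and $V[x,y]$ for a
subpath given by its end vertices or by their indices.

A path is \emph{$\kappa$-straight} if the ends of each of its subpaths of length
$l$ are at distance at least $(1-\kappa)l$. \emph{Straight} means
$\delta$-straight. Straight paths are simple, and their subpaths are straight. A
path in a van Kampen diagram $\Delta$ is \emph{straight in $\Delta$} if this
condition holds for the metric of $\Delta$. This is the case whenever its image
in $X$ is straight.

\paragraph{1.2. Circles and contiguity.}
We use the presentation of $B$ from \cite[\S\S18--19]{Ol}. Its relators are the
words $A^n$, where $A$ runs over a certain set of words called \emph{periods}. A
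\emph{circle} is a closed path $C$ in $X$ labelled by some $A^n$. Its length is
$r=n|A|$, and we parametrize it by arc length, from any vertex and in either
direction. The element $a=C(|A|)C(0)^{-1}$ \emph{rotates} it:
$aC(i)=C(i+|A|)$ for all $i$.

All diagrams are reduced disc diagrams over this presentation. As in \cite{Ol},
auxiliary $0$-cells are used to make cuts simple, and they are ignored when
counting cells and lengths. The contour of a diagram is divided into
\emph{sections}. A \emph{contiguity subdiagram} $\Gamma$ of a cell $\pi$ to a
section \cite[\S14]{Ol} is a disc not containing $\pi$. It is bounded by an
\emph{inner arc} $q$ on $\partial\pi$, an \emph{outer arc} $q'$ on the section,
and two \emph{side arcs}. If $\pi$ has perimeter $r$, the \emph{degree} of
$\Gamma$ is $\psi=|q|/r$.

\paragraph{1.3. Olshanskii's theorems.}
Reduced diagrams are A-maps \cite[Lemma~19.4]{Ol}. For large odd $n$, the small
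parameters of that theory may all be taken less than $\theta$. We use the
following four facts.

\begin{itemize}
\item[(O1)] If a diagram has a cell and its contour has at most four sections,
then some cell has disjoint contiguity subdiagrams to the sections, at most one
to each, of total degree greater than $1-\theta$ \cite[Corollary~16.1]{Ol}.

\item[(O2)] Side arcs have length less than $\theta r$ \cite[Lemma~15.3]{Ol}.

\item[(O3)] Let an arc $q$ of a cell with period $A$ lie on the contour of a
subdiagram $\Gamma$ that does not contain this cell. Then $q$ is
$\theta$-straight in $\Gamma$, and every contiguity subdiagram in $\Gamma$ of
degree at least $1/10$ to $q$ has outer arc shorter than $2|A|$. (The arc $q$ is
a smooth section of rank $|A|$ by \cite[Lemma~15.1]{Ol}. The first assertion is
then \cite[Theorem~17.1]{Ol}, and the second is part of the definition of
smoothness.)

\item[(O4)] An arc of length at most $r/2$ on a circle of length $r$ is
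$\theta$-straight in $X$ \cite[Lemma~19.5 and Theorem~17.1]{Ol}.
\end{itemize}

By (O2) and (O3), the outer arc satisfies
\begin{equation}\label{outer}
|q'|\ge(\psi-3\theta)r .
\end{equation}
If the section is straight in the diagram, comparison with the path around the
other side of the cell gives $(1-\delta)|q'|\le(1-\psi+2\theta)r$. Hence in this
case
\begin{equation}\label{half}
\psi\le0.51,\qquad |q'|\le r .
\end{equation}
By (O1) and \eqref{outer}, $X$ has no cycles shorter than $n/2$.

Consider a cell as in (O1). An arc of its boundary running between two of the
inner arcs, together with the two adjacent side arcs, will be called a
\emph{bridge}. (The two inner arcs may coincide.) A bridge joins ends of outer
arcs. Its length is less than $(\psi+3\theta)r$, where $\psi$ is the total
degree of the inner arcs that it contains.

\section{Random walks on groups. Definitions}

\paragraph{2.1. The walk.}
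Let $(g_t)_{t\in\Z}$ be independent with law $\mu$, and put $w_0=e$ and
$w_t=w_{t-1}g_t$. The process $(w_{-s})_{s\ge0}$ is independent of
$(w_t)_{t\ge0}$. It is the random walk of the reflected measure, which satisfies
the same assumptions as $\mu$.

Since $B$ is non-amenable \cite{Ad}, convolution by $\mu$ has spectral radius
less than $1$ on $\ell^2(B)$ \cite{DG}. So there are $C_0$ and $\rho<1$ with
\begin{equation}\label{decay}
\mu^{*t}(g)\le C_0\rho^t\qquad(g\in B,\ t\ge0).
\end{equation}
By the subadditive ergodic theorem, $|w_t|/t$ converges almost surely and in
mean to a constant $\ell$, and $\ell>0$ by \eqref{decay}. The law of large
numbers for $\sum|g_u|$ shows that almost surely
\begin{equation}\label{short}
d(w_t,w_{t'})=o(t)\qquad\text{when }t\to\infty\text{ and }t'/t\to1 .
\end{equation}

\paragraph{2.2. Boundaries.}
A \emph{$\mu$-boundary} is an equivariant measurable quotient of the
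PF-boundary. If the walk converges almost surely in a compactification to which
the left action extends continuously, then the law of the limit defines a
$\mu$-boundary. We use the following criterion \cite[Theorem~5.5]{Kai}.

\begin{proclaim}{Ray criterion}
Let $\mu$ have a finite first moment on a finitely generated group, and let $b$
be the point of a $\mu$-boundary determined by the path. If there are measurable
maps $\pi_t$ from this boundary to the group with $d(\pi_t(b),w_t)=o(t)$ almost
surely, then it is the PF-boundary.
\end{proclaim}

\section{The Burnside group. Lemmas}

\begin{proclaim}{3.1. Lemma (on bands)}
Let a diagram $\Delta$ have contour $p_1Vp_2U^{-1}$, where $U$ and $V$ are
straight in $\Delta$. Let $V=V_1zV_2$, where $z$ is an edge, and suppose that
$|p_i|\le c|V_i|$ for $i=1,2$. Then one of the following holds.
\begin{itemize}
\item[\rm 1)] The edge $z$ lies on $U$.
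\item[\rm 2)] In some subdiagram, a cell of perimeter $r$ has contiguity
subdiagrams of degree greater than $0.4$ to subpaths of both $U$ and $V$, and
the outer arc on $V$ is within $20r$ of $z$ along $V$.
\end{itemize}
\end{proclaim}

\begin{proof}
Consider the subdiagrams bounded by a subpath of $V$ containing $z$, a subpath
of $U$, and two paths $p_1,p_2$ satisfying the same inequalities. Replace
$\Delta$ by one of them that has the fewest cells and, subject to this, the
shortest $p_1,p_2$.

If there are no cells, the contour traverses $z$ a second time. It does not do
so along $V$, which is simple. If it did so along $p_i$, then
$(1-\delta)|V_i|<|p_i|$, which is false. Hence 1) holds.

Otherwise, take a cell as in (O1), of perimeter $r$. Denote its contiguity
subdiagrams by $\Gamma_1,\Gamma_V,\Gamma_2,\Gamma_U$ and their degrees by
$\psi_1,\psi_V,\psi_2,\psi_U$, with degree $0$ for an absent one.

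Suppose first that $\psi_1,\psi_2\le10c$. By \eqref{half}, $\psi_U,\psi_V>0.4$.
The two bridges between $\Gamma_V$ and $\Gamma_U$ have length at most $20cr$. If
$z$ were farther than $20r$ from the outer arc on $V$, the bridge facing $z$
would cut off an admissible subdiagram with fewer cells. So 2) holds.

It remains to exclude $\psi_1>10c$, the case $\psi_2>10c$ being symmetric. By
\eqref{outer}, the outer arc on $p_1$ has length at least $9cr$, so
$r\le|V_1|/9$. If $\Gamma_2$ were present, the ends of $V$ would be joined by a
path of length at most $|p_1|+|p_2|+2r\le(c+2/9)|V|$, contrary to straightness.
Thus $\Gamma_2$ is absent, and the bridge facing $p_2$ has length less than
$3\theta r$.

This bridge starts on $V$, or on $p_1$ if $\Gamma_V$ is absent. It ends on $U$,
or on $p_1$ if $\Gamma_U$ is absent. Complete it by pieces of $p_1$ to a path
$p_1'$ between $U$ and $V$. The omitted part of $p_1$ has length
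$\lambda\ge9cr$, so
$$|p_1'|\le|p_1|-\lambda+3\theta r\le|p_1|-\lambda/2 .$$
The ends of $p_1$ and $p_1'$ on $V$ either coincide or are joined by a path that
runs along the omitted part and then around the cell. By straightness, their
distance along $V$ is at most $2\lambda+2r\le\lambda/(2c)$. Therefore the new
end precedes $z$, and the part $V_1'$ of $V$ between it and $z$ satisfies
$$c|V_1'|\ge c|V_1|-\lambda/2\ge|p_1'| .$$
So $p_1'$ cuts off an admissible subdiagram with fewer cells, a contradiction.
\end{proof}

\paragraph{Definition.}
A circle $C$ of length $r$ \emph{follows} a path $V$ in $X$ if
$r/10\le|V|\le r$ and, for some parametrization of $C$,
$$d(V(i),C(i))\le2\delta r\qquad(0\le i\le|V|).$$
It then also follows every subpath of $V$ of length at least $r/10$.

\begin{proclaim}{3.2. Lemma}
Let $\Gamma$ be a contiguity subdiagram of degree at least $0.2$ to a section
that is straight in the diagram. Then the circle bounding the cell follows the
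outer arc.
\end{proclaim}

\begin{proof}
Let $q,q'$ be the inner and outer arcs, oriented in the same direction, and let
$A$ be the period of the cell. By \eqref{outer} and \eqref{half},
$r/10\le|q'|\le r$.

Let $z$ be an edge of $q'$ at distance at least $\theta r/c$ from both ends.
Apply Lemma~3.1 to $\Gamma$ with $V=q'$ and $U=q$. In case 2), let $r'$ be the
perimeter of the cell obtained. By \eqref{outer} and (O3), $r'/3<2|A|=2r/n$. So
in either case $z$ is within $140r/n$ of $q$. Vertices near the ends of $q'$ are
joined to $q$ through the side arcs. Hence each vertex $q'(i)$ is within
$2\theta r/c$ of some $q(j)$, in the metric of $\Gamma$.

Both arcs are straight in $\Gamma$, and their initial vertices are within
$\theta r$ of each other. Thus $(1-\delta)i\le j+3\theta r/c$ and
$(1-\delta)j\le i+3\theta r/c$. So $|i-j|\le(\delta+3\theta/c)r$. For the circle
$C$ parametrized along $q$, this gives
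$d(q'(i),C(i))\le(\delta+5\theta/c)r\le2\delta r$.
\end{proof}

\begin{proclaim}{3.3. Corollary}
Let $U$ and $V=V_1zV_2$ be straight paths in $X$. Suppose that their initial
vertices are within $c|V_1|$ of each other and their terminal vertices are
within $c|V_2|$. Then either the edge $z$ lies on $U$, or a circle of some
length $r$ follows subpaths $U'\subset U$ and $V'\subset V$, both of length at
least $r/3$, with $V'$ within $20r$ of $z$ along $V$.
\end{proclaim}

\begin{proof}
Join the corresponding ends by geodesics and fill the resulting loop with a
reduced diagram. Apply Lemmas~3.1 and~3.2 and inequality \eqref{outer}.
\end{proof}

A path is \emph{cube-free} if its label is reduced and has no nonempty subword
of the form $WWW$.

\begin{proclaim}{3.4. Lemma (on cube-free paths)}
Every cube-free path is geodesic. No circle follows it, and every contiguity
subdiagram to it has degree less than $\eps_0$.
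\end{proclaim}

\begin{proof}
We prove by induction on $|V|$ that a cube-free path $V$ is geodesic and
satisfies the following condition.
\begin{itemize}
\item[$(*)$] If $q$ is an arc of a circle of length $r$ and
$\eps_0r\le|q|\le r/2$, then the ends of $V$ are not both within $c|q|/4$ of the
corresponding ends of $q$.
\end{itemize}
Condition $(*)$ for $V$ and its subpaths implies the remaining assertions.
Indeed, a circle following $V$ violates $(*)$ for a subpath of length
$\lceil r/10\rceil$, since $2\delta\le c/40$. A contiguity subdiagram of degree
in $[\eps_0,1/2]$ violates it by (O2), since $\theta\le c\eps_0/4$. Larger
degrees are excluded by Lemma~3.2.

By induction, the proper subpaths of $V$ are geodesic, so the ends of $V$ are at
distance at least $|V|-2$. If $|V|\ge2/\delta$, then $V$ is straight. If
$|V|<2/\delta$, then $V$ is geodesic because $X$ has no short cycles. Also by
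induction, no circle follows a proper subpath of $V$. Hence the second
alternative of Corollary~3.3 cannot occur when $V$ is either of the two paths.

Compare $V$ with a geodesic having the same ends. Every edge of $V$ lies on that
geodesic, so $V$ is geodesic. If $(*)$ fails, compare $q$ with $V$, using (O4).
Every edge in the middle half of $q$ lies on $V$. As $V$ is simple, its label or
the inverse of its label contains a periodic word with at least $\eps_0n/2-2$
periods. This word contains a cube, a contradiction.
\end{proof}

\section{A theorem about vertices of straight paths}

For $x,y\in B$, let $\Sigma(x,y)$ be the set of vertices $v$ with the following
property: there is a straight path $V_1V_2$, with $V_1$ ending at $v$, that
starts within $c|V_1|/3$ of $x$ and ends within $c|V_2|/3$ of $y$. Such a path
has length at most $(1+c)\,d(x,y)$. Put
$$\sigma(R)=\max\{|\Sigma(x,y)|:\ d(x,y)\le R\}.$$
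The ends of these paths range over exponentially many vertices. Nevertheless,
the following holds.

\begin{proclaim}{Theorem about vertices of straight paths}
$\log\sigma(R)=o(R)$ as $R\to\infty$.
\end{proclaim}

\begin{proof}
Let $R=d(x,y)\ge100$, and fix a geodesic $U$ from $x$ to $y$. Put $R'=R/10^4$.

\begin{proclaim}{Claim}
There is a set $D$, depending only on $U$, with
$|D|\le2n^2(R+1)^2\sigma(R')^3$ and the following property. Every straight path
$V$ whose ends are within $c|V|/3$ of $x$ and $y$ has a vertex in $D$ at
distance at least $|V|/310$ along $V$ from both of its ends.
\end{proclaim}

To construct $D$, make the following choices in all possible ways:
\begin{itemize}
\item[--] vertices $u_1,u_2$ of $U$ with $d(u_1,u_2)\le R'$;
\item[--] vertices $f,f'\in\Sigma(u_1,u_2)$;
\item[--] two of the at most $n$ vertices $(f'f^{-1})^jf$, say $f_1,f_2$, with
$d(f_1,f_2)\le R'$.
\end{itemize}
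Let $D$ be the union of $U$ and all the sets $\Sigma(f_1,f_2)$. The bound on
$|D|$ is immediate.

Apply Corollary~3.3 to a middle edge $z$ of $V$. If $z$ lies on $U$, either end
of $z$ will do. Otherwise a circle $C$ of length $r=n|A|$ follows $U'\subset U$
and $V'\subset V$, and $r\le3R$. Put $h=\lfloor r/10^6\rfloor$. Then
$$2|A|\le h,\qquad 3h\le R',\qquad 2\delta r\le ch/3 .$$

Take $u_1=U'(0)$ and $u_2=U'(3h)$, and parametrize $C$ along $U'$. The arc
$C[0,3h]$ is straight by (O4), and its ends are within $2\delta r$ of $u_1$ and
$u_2$. Hence $f=C(h)$ and $f'=C(h+|A|)$ belong to $\Sigma(u_1,u_2)$. The element
$f'f^{-1}$ rotates $C$, so the vertices $(f'f^{-1})^jf$ are spaced at intervals
$|A|$ around $C$.

Let $p$ be a middle vertex of $V'$. On each side of $p$ choose a vertex of $V'$,
at a distance between $h$ and $h+|A|$ from $p$ along $V'$, whose corresponding
vertex on $C$ is of the form $(f'f^{-1})^jf$. Call these two vertices of $C$
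$f_1$ and $f_2$. Then $d(f_1,f_2)\le3h$, and the chosen piece of $V'$ shows that
$p\in\Sigma(f_1,f_2)\subset D$. Finally, the distance along $V$ from $p$ to
either end is at least
$$\max\big(r/7,\ |V|/2-22r\big)\ge|V|/310 .$$
This proves the claim.

Now let $v\in\Sigma(x,y)$ lie on a path $V$ as in the definition, and let
$p\in D$ be given by the claim. If $v$ does not precede $p$, the part of $V$
after $p$ shows that $v\in\Sigma(p,y)$. Here
$$d(p,y)\le(1-1/310+c/3)|V|\le0.997R .$$
If $v$ precedes $p$, then likewise $v\in\Sigma(x,p)$ and $d(x,p)\le0.997R$.
Consequently, for large $R$,
$$\sigma(R)\le4n^2(R+1)^2\,\sigma(R/10^4)^3\,\sigma(0.997R).$$
The number $\alpha=\limsup R^{-1}\log\sigma(R)$ is finite, because
$\Sigma(x,y)$ lies in a ball of radius $2R$. The last inequality gives
$\alpha\le(0.0003+0.997)\alpha$. So $\alpha=0$.
\end{proof}

\section{Random walks on the Burnside group. Lemmas}

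Put $t(i)=\lfloor i/\ell\rfloor$.

\begin{proclaim}{5.1. Lemma}
For almost every path there is a $\delta/2$-straight ray $V$ from $e$ with
$d(V(i),w_{t(i)})=o(i)$.
\end{proclaim}

\begin{proof}
For fixed $k$, join $w_0,w_k,w_{2k},\dots$ by geodesics. By the law of large
numbers, the length of this broken line up to time $t$ is
$(\mathbf E|w_k|/k+o(1))t$, and $\mathbf E|w_k|/k\to\ell$ as $k\to\infty$. Now
let $k$ increase through the powers of $2$, sufficiently slowly for the given
path. We obtain a ray $P$ through points $w_{t_j}$, with $t_{j+1}/t_j\to1$, that
reaches $w_{t_j}$ after $\ell t_j+o(t_j)$ edges. By \eqref{short},
$$d(P(i),w_{t(i)})=o(i),\qquad |P(i)|=i-o(i).$$

Give the edges of $P$ weight $1-\delta/2$ and all other edges weight $1$. Let
$V_N$ be a path of least weight from $e$ to $P(N)$. Comparing its subpaths with
geodesics shows that it is $\delta/2$-straight. Suppose that $V_N(j)=P(i)$ and
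that exactly $f$ of the first $j$ edges of $V_N$ are not on $P$. Then
$$(1-\delta/2)j+\delta f/2\le(1-\delta/2)i,\qquad j\ge|P(i)| .$$
So $j=i-o(i)$ and $f=o(i)$, uniformly in $N$. For an arbitrary $j$, apply this
to the first vertex of $P$ that $V_N$ meets at or after step $j$. We get
$d(V_N(j),P(j))=o(j)$, again uniformly in $N$. Any pointwise limit of a
subsequence of the $V_N$ is the required ray.
\end{proof}

\begin{proclaim}{5.2. Lemma (on large circles)}
For almost every path, every ray $V$ as in Lemma~5.1 has the following property.
There is $r_0$ such that no circle of length $r\ge r_0$ follows a subpath of
$V[0,21r]$.
\end{proclaim}

\begin{proof}
Fix a small $\eps>0$, and let $K_r$ be the ball of radius $\eps r$ about $e$.
Let $E_r$ be the event that there are times $0\le s\le s'\le u<v\le21r/\ell$
satisfying
$$v-u\ge\frac r{100\ell},\qquad d(w_s,w_{s'})\le r,\qquad
w_u^{-1}w_v\in K_r\,\Sigma(w_s,w_{s'})^{-1}\,\Sigma(w_s,w_{s'})\,K_r .$$
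For fixed times, the set on the right is determined by the walk up to time $u$,
and $w_u^{-1}w_v$ is independent of that part of the walk. By \eqref{decay},
$$\mathbf P(E_r)\le(1+21r/\ell)^4\,|K_r|^2\,\sigma(r)^2\,C_0\,\rho^{\,r/(100\ell)} .$$
If $\eps$ is small enough, the theorem of Section~4 shows that this bound decays
exponentially in $r$. So almost surely only finitely many $E_r$ occur.

We show that, for large $r$, a circle as in the statement forces $E_r$. Let it
have period $A$, and let it follow a subpath starting at $V(i)$. Choose a
multiple $h$ of $3|A|$ with $r/25\le h\le r/20$, and let $a\in B$ rotate the
circle by $h$. Then
$$d\big(a^{-1}V(i+h+j),V(i+j)\big)\le4\delta r\qquad(0\le j\le h).$$
Put $s=t(i)$, $s'=t(i+h)$, $u=t(i+4h/3)$ and $v=t(i+5h/3)$. For large $r$, the
straight path $a^{-1}V[i+h,i+2h]$ has its ends within $5\delta r$ of $w_s$ and
$w_{s'}$. Since $5\delta r\le ch/9$, the two vertices that divide it into thirds
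belong to $\Sigma(w_s,w_{s'})$. For large $r$, they are within $\eps r$ of
$a^{-1}w_u$ and $a^{-1}w_v$, respectively. This gives the required inclusion for
$w_u^{-1}w_v$. The conditions on $v-u$ and $d(w_s,w_{s'})$ follow from the
bounds on $h$.
\end{proof}

\section{Proof of Theorem 1}

The plan is to insert a long cube-free segment between the past and the future,
and to show that no geodesic can avoid its middle edge.

Fix a typical pair of paths $(w_{-s})_{s\ge0}$ and $(w_t)_{t\ge0}$. Let $V_-$
and $V_+$ be the rays given for them by Lemma~5.1, and let $r_0$ serve for both
in Lemma~5.2. The Thue--Morse sequence in the letters $a_1,a_2$ is cube-free,
and it has arbitrarily long subwords with any prescribed first and last letters.
So we can choose an arbitrarily long cube-free path $Z$ from $e$, ending at some
$g$, such that the bi-infinite path
$$V=V_-^{-1}\cdot Z\cdot gV_+$$
is reduced. We refer to the translate $gV_+$ also as $V_+$. Let $z$ be a middle
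edge of $Z$, and let $L$ be its distance to the nearer end of $Z$. We require
$L\ge21r_0$.

\begin{proclaim}{Claim (1)}
The path $V$ is straight.
\end{proclaim}

\begin{proof}
Otherwise, let $V[x,y]$ be a shortest subpath with
$d(x,y)<(1-\delta)|V[x,y]|$, and let $T$ be a geodesic from $x$ to $y$. The
paths $T$ and $V[x,y]$ are reduced and distinct, so a diagram between them has a
cell. Take as sections $T$ and the parts of $V[x,y]$ lying in $V_-$, $Z$ and
$V_+$. Let a cell of perimeter $r$ be given by (O1). Its degree to $Z$ is less
than $\eps_0$ by Lemma~3.4. Each of its other degrees is at most $0.51$ by
\eqref{half}.

Suppose that the cell has contiguity subdiagrams to both rays. One of their
degrees exceeds $0.24$, say the one to $V_+$. The bridge facing $Z$ joins some
$x'\in V_-$ to some $y'\in V_+$ and has length at most $2\eps_0r$. Since
$V[x',y']$ is a proper subpath of $V[x,y]$, minimality gives
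$|V[x',y']|\le3\eps_0r$. Hence $r\ge|Z|\ge r_0$. By Lemma~3.2, the circle
bounding the cell follows a subpath of $V_+[0,2r]$. This contradicts Lemma~5.2.

Thus there is no contiguity subdiagram to one of the rays, say $V_-$. Then the
degrees to $V_+$ and to $T$ both exceed $0.48$. The bridge between them that
faces $x$ joins some $y'\in V_+$ to some $y''\in T$ and has length at most
$2\eps_0r$. By \eqref{outer}, $\lambda=|V[y',y]|\ge0.4r$. Since $V_+$ is
$\delta/2$-straight,
$$|T[y'',y]|\ge(1-\delta/2)\lambda-2\eps_0r .$$
As $4\eps_0r\le\delta\lambda/2$, we obtain
$$d(x,y')\le|T|-|T[y'',y]|+2\eps_0r\le|T|-(1-\delta)\lambda<(1-\delta)|V[x,y']| .$$
This contradicts the minimality of $V[x,y]$.
\end{proof}

\begin{proclaim}{Claim (2)}
No circle of any length $r$ follows a subpath of $V$ that has length at least
$r/3$ and lies within $20r$ of $z$ along $V$.
\end{proclaim}

\begin{proof}
Such a circle would follow a piece of length at least $r/9$ contained in one of
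$V_-$, $Z$, $V_+$. The case of $Z$ is excluded by Lemma~3.4. In the other cases
$21r\ge L$, so $r\ge r_0$, and the piece lies in $V_\pm[0,21r]$. This
contradicts Lemma~5.2.
\end{proof}

\begin{proclaim}{Claim (3)}
If $L$ is large enough, then for all $s,t\ge0$ every geodesic from $w_{-s}$ to
$gw_t$ contains $z$.
\end{proclaim}

\begin{proof}
By Lemma~5.1, the distance from $gw_t$ to the vertex of $V_+$ with index
$\lfloor\ell t\rfloor$ is $o(t)$. For large $L$ it is therefore at most
$c(L+\lfloor\ell t\rfloor)$ for every $t\ge0$. The same holds for $w_{-s}$ and
$V_-$. Apply Corollary~3.3 to the geodesic and the corresponding subpath of $V$,
which is straight by Claim~(1). The second alternative is excluded by Claim~(2).
\end{proof}

Thus, almost surely, there exist $g,o\in B$ such that all geodesics from
$w_{-s}$ to $gw_t$, for all $s,t\ge0$, pass through $o$. Since $B$ is countable,
some fixed pair $g,o$ has this property with positive probability. Choose
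$k\ge1$ with $\mu^{*k}(g)>0$. The variables
$$(w_{-s})_{s\ge0},\qquad w_k,\qquad (w_k^{-1}w_{k+t})_{t\ge0}$$
are independent, and the last has the same law as $(w_t)_{t\ge0}$. Hence, with
positive probability, every geodesic from $w_s$, $s\le0$, to $w_t$, $t\ge k$,
passes through $o$. The ergodic theorem for the shift of the increments
completes the proof of Theorem~1. \qed

\section{Proof of Theorem 2}

Let $u_1<u_2<\cdots$ be the times given by Theorem~1, and put $o_j=w_{u_j}o$.
These times have a positive density, so $u_{j+1}/u_j\to1$.

For every $s\le0$, every $j$ and every $t\ge u_j+k$, we have
\begin{equation}\label{horo}
d(w_s,w_t)-|w_t|=d(w_s,o_j)-|o_j| .
\end{equation}
Let $g\in B$. By nondegeneracy, $w_s=g$ with positive probability for some
$s\le0$, and this event is independent of $(w_t)_{t\ge0}$. So, almost surely,
the sequence $d(g,w_t)-|w_t|$ is eventually constant. This proves convergence to
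some $b\in\partial B$. The action of $B$ extends continuously to the
horofunction compactification, so $(\partial B,\nu)$ is a $\mu$-boundary.

Associate with $b$ a ray $\xi=\xi_b$ from $e$ by the following rule: at each
vertex, take the edge with the least label along which $b$ decreases by $1$. The
same rule, applied to the function $d(\cdot,w)$, spells the word $\NF(w)$. The
first $i$ steps of the rule depend only on the values of the function on the
ball of radius $i$, up to an additive constant. Since
$d(\cdot,w_t)-|w_t|\to b$ pointwise and $|w_t|\to\infty$,
\begin{equation}\label{conv}
\NF(w_t)\to\xi\quad\text{letter by letter.}
\end{equation}

For large $t$, the geodesic $\NF(w_t)$ passes through $o_j$. Hence
$\xi(|o_j|)=o_j$. We also have $|o_j|=\ell u_j+o(u_j)$ and
$d(o_j,w_{u_j})=|o|$. Together with \eqref{short} and $u_{j+1}/u_j\to1$, this
gives
\begin{equation}\label{track}
d\big(w_t,\xi(\lfloor\ell t\rfloor)\big)=o(t).
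\end{equation}
The ray criterion, with $\pi_t(b)=\xi_b(\lfloor\ell t\rfloor)$, shows that
$(\partial B,\nu)$ is the PF-boundary. Theorem~2 is proved. \qed

\section{The stability of the geodesic normal form}

\begin{proof}[Proof of Theorem 3]
Stability is \eqref{conv}, and the last assertion of the theorem is
\eqref{track}. The limit word is a measurable function of $b$, so by Theorem~2
it remains to show that it determines $b$.

The sequence $d(g,\xi(i))-i$ is non-increasing in $i$. For $g=w_s$ with $s\le0$,
equation \eqref{horo} shows that it equals $b(g)$ whenever $i=|o_j|$. By the
independence argument of Section~7, almost surely
$$b(g)=\lim_{i\to\infty}\big(d(g,\xi(i))-i\big)\qquad\text{for all }g\in B .$$
Thus $b\mapsto\xi_b$ is an isomorphism of measure spaces. It carries the action
of $B$ on $(\partial B,\nu)$ to an action on limit words, given by
$g\cdot\xi_b=\xi_{gb}$.
\end{proof}

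\begin{proof}[Proof of the Corollary]
The ray $\xi_{gb}$ is the translate by $g$ of the ray obtained from $b$ by the
same rule, started at $g^{-1}$. If $g^{-1}=w_s$ for some $s\le0$, the latter ray
passes through $o_1$, and from there on it coincides with $\xi$. By
independence, the two rays merge almost surely for every $g$. Let $W$ be the
prefix of $\xi$ leading to a common vertex, and write $\xi=W\xi'$. A prefix of a
lexicographically least geodesic word is again such a word. Hence
$g\cdot\xi=\NF(gW)\xi'$. The second assertion is the Poisson formula for the
PF-boundary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AdB} S.\,I.~Adian, \emph{The Burnside Problem and Identities in
Groups}, Springer, 1979.

\bibitem{Ad} S.\,I.~Adian, Random walks on free periodic groups, \emph{Izv.
Akad. Nauk SSSR Ser. Mat.} 46 (1982), 1139--1149.

\bibitem{CFFT} K.~Chawla, B.~Forghani, J.~Frisch, G.~Tiozzo, The Poisson
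boundary of hyperbolic groups without moment conditions, arXiv:2209.02114.

\bibitem{DG} Y.~Derriennic, Y.~Guivarc'h, Th\'eor\`eme de renouvellement pour
les groupes non moyennables, \emph{C. R. Acad. Sci. Paris} 277 (1973).

\bibitem{DS} C.~Dru\c tu, M.~Sapir, Tree-graded spaces and asymptotic cones of
groups, \emph{Topology} 44 (2005), 959--1058.

\bibitem{Fu} H.~Furstenberg, Boundary theory and stochastic processes on
homogeneous spaces, \emph{Proc. Sympos. Pure Math.} 26 (1973), 193--229.

\bibitem{GM} F.~Gautero, F.~Math\'eus, Poisson boundary of groups acting on real
trees, arXiv:0911.0616.

\bibitem{Gou} S.~Gou\"ezel, Exponential bounds for random walks on hyperbolic
spaces without moment conditions, \emph{Tunisian J. Math.} 4 (2022).

\bibitem{Gn} A.~Gournay, Harmonic projections, recurrent extensions and
stability of the Liouville property, arXiv:2602.00187.

\bibitem{HMM} P.~Ha\"{\i}ssinsky, P.~Mathieu, S.~M\"uller, Renewal theory for
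random walks on surface groups, \emph{Ergodic Theory Dynam. Systems} 38 (2018).

\bibitem{Kai} V.\,A.~Kaimanovich, The Poisson formula for groups with hyperbolic
properties, \emph{Ann. of Math.} 152 (2000), 659--692.

\bibitem{KM} V.\,A.~Kaimanovich, H.~Masur, The Poisson boundary of the mapping
class group, \emph{Invent. Math.} 125 (1996), 221--264.

\bibitem{KV} V.\,A.~Kaimanovich, A.\,M.~Vershik, Random walks on discrete
groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.

\bibitem{KaMa} A.~Karlsson, G.\,A.~Margulis, A multiplicative ergodic theorem
and nonpositively curved spaces, \emph{Comm. Math. Phys.} 208 (1999), 107--123.

\bibitem{LP} R.~Lyons, Y.~Peres, Poisson boundaries of lamplighter groups: proof
of the Kaimanovich--Vershik conjecture, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{Lys} I.~Lysenok, A sample iterated small cancellation theory for groups
of Burnside type, \emph{Moscow J. Comb. Number Theory} 12 (2023).

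\bibitem{MT} J.~Maher, G.~Tiozzo, Random walks on weakly hyperbolic groups,
\emph{J. Reine Angew. Math.} 742 (2018), 187--239.

\bibitem{Ol} A.\,Yu.~Olshanskii, \emph{Geometry of Defining Relations in
Groups}, Kluwer, 1991.

\bibitem{Ver} A.\,M.~Vershik, Dynamic theory of growth in groups: entropy,
boundaries, examples, \emph{Russian Math. Surveys} 55 (2000), 667--733.

\bibitem{VM} A.\,M.~Vershik, A.\,V.~Malyutin, Boundaries of braid groups and
Markov--Ivanovsky normal form, arXiv:0707.1109.

\end{thebibliography}

\end{document}
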